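# Linear waves do not determine a time-dependent medium in the causal diamond

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the wave equation in $n\ge2$ space dimensions, with sources and measurements in a half-space during a time interval of any finite length. We prove that any two smooth compactly supported potentials on the other side can be given exactly the same data, by placing smooth real potentials in an arbitrarily thin layer in front of them. We also construct smooth Lorentzian metrics, arbitrarily close to the Minkowski metric, that have the same data but are not conformally equivalent in the causal diamond. It follows that the full Dirichlet-to-Neumann map of a bounded Euclidean domain need not determine a time-dependent potential in the region allowed by finite speed of propagation. These results answer questions of Feizmohammadi–Oksanen and Liu–Saksala–Yan in the negative. They also show that the linear analogue of the Kurylev–Lassas–Uhlmann theorem is false.

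## 1. Introduction

Let $P=\Box_g+q$ be a wave operator with smooth time-dependent coefficients. Its *source-to-solution map* on an open set $U$ sends $f\in C_c^\infty(U)$ to $u|_U$, where $u$ is the retarded solution of $Pu=f$. This map depends only on the coefficients in the *causal diamond* of $U$, the set of points that can receive a signal from $U$ and send one back. For the Dirichlet-to-Neumann (DN) map on $(0,T)\times\partial\Omega$, the corresponding set is
$$\mathcal D=\{(t,x):\operatorname{dist}(x,\partial\Omega)<t<T-\operatorname{dist}(x,\partial\Omega)\}.$$
The basic question is whether the data determine the coefficients in this region, up to the natural gauge.

### Previous results

For time-independent coefficients the answer is yes, by the boundary control method [Be, BK] and Tataru's unique continuation theorem [Ta]. Eskin [Es] extended this method to coefficients that are analytic in time. For smooth coefficients the required unique continuation fails [AB]. That failure obstructs the method but does not decide the inverse problem.

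Uniqueness theorems for general smooth coefficients use additional geometry or additional data.

* One line of work inverts a ray transform [St, KO, FIKO]. It includes the paper of Liu, Saksala and Yan [LSY], which uses data at the initial and final times.
* Alexakis, Feizmohammadi and Oksanen recover a potential under curvature bounds, or near the Minkowski geometry [AFO1, AFO2].
* Most recently, Filippas and Oksanen [FiO] recover a potential under a null-cone foliation condition. Oksanen, Rakesh and Salo [ORS] prove semiglobal uniqueness for metrics.

For *nonlinear* equations, local data do suffice. Kurylev, Lassas and Uhlmann [KLU] recover the conformal class of the metric in the causal diamond, and Feizmohammadi and Oksanen [FO] recover a potential there. The latter authors point out that the linear problem is open even in Minkowski space. Recovery of the lower order terms in the optimal set $\mathcal D$ from lateral boundary data is stated as an open problem in [LSY, §1.1].

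The known smooth counterexamples have a different nature. Those of Oksanen and Sarkkinen [OS] change the metric in a region that is causally inaccessible. Those of Liimatainen and Oksanen [LO] use conformal rescalings and concern certain restrictions of the DN map.

### New results

Fix $n\ge2$ and $T,a>0$. Write
$$X=(t,x)=(t,y,z)\in\mathbb R\times\mathbb R^{n-1}\times\mathbb R,\qquad Y=(t,y).$$
Let $g_0=-dt^2+dx^2$, $\Box_g=-\operatorname{div}_g\nabla_g$ and $\Box=\Box_{g_0}=\partial_t^2-\Delta_x$. Let $L(P)$ be the source-to-solution map of $P$ on
$$\mathcal O=(0,T)\times\{z<0\}.$$
The causal diamond of $\mathcal O$ contains $\{0<z<\min(t,T-t)\}$. A *layer* is a smooth function on $\mathbb R^{1+n}$ that is bounded with all its derivatives and supported in $\{0<z<a\}$.

**Theorem 1.** *Let $\mathcal V$ be a bounded subset of $C_c^\infty(\{z>a\};\mathbb R)$, for instance any finite set. There are a real layer $q_*$ and, for each $V\in\mathcal V$, a real layer $w_V$ such that*
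$$L(\Box+V+w_V)=L(\Box+q_*).$$

No smallness is assumed. In particular, infinite-dimensional families of real potentials that differ inside the diamond have identical data. Small perturbations, including perturbations of the metric, can be hidden by small layers.

**Theorem 2.** *Let $\gamma$ be a real symmetric $2$-tensor and $V$ a real function, both smooth and compactly supported in $\{z>a\}$. Let $N\in\mathbb N$ and $\theta>0$, and put $P=\Box_{g_0+\varepsilon\gamma}+\varepsilon V$. For all sufficiently small $\varepsilon$ there are real layers $w,q_*$ and a complex layer $w'$, all of $C^N$ norm less than $\theta$, such that*
$$L(P+w)=L(\Box+q_*),\qquad L(P+w')=L(\Box).$$

**Theorem 3.** *Let $X_0\in(0,T)\times\{z>0\}$. There are smooth Lorentzian metrics $g_1,g_2$ on $[0,T]\times\mathbb R^n$, arbitrarily close to $g_0$ in any given $C^N$ norm, with the following properties:*

1. *$g_1=g_2$ on $\mathcal O$, and $L(\Box_{g_1})=L(\Box_{g_2})$;*
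2. *$g_2$ is conformal to $g_0$, but $g_1$ is not conformally flat in any neighbourhood of $X_0$.*

**Corollary 4.** *Let $\Omega_1\subset\mathbb R^n$ be a smooth bounded convex domain. Let $X_0=(t_0,x_0)$ satisfy $0<\operatorname{dist}(x_0,\Omega_1)<\min(t_0,T-t_0)$.*

*(a) There are real smooth potentials, arbitrarily small in $C^\infty$, that differ at $X_0$ and have the same source-to-solution map on $(0,T)\times\Omega_1$.*

*(b) Let $\Omega=\Omega_0\setminus\overline{\Omega_1}$, where $\Omega_0\supset\Omega_1$ is a smooth bounded domain with $\operatorname{dist}(\Omega_1,\partial\Omega_0)>T$. There are real smooth potentials, arbitrarily small in $C^\infty$, that differ at $X_0\in\mathcal D$ and have the same DN map on all of $(0,T)\times\partial\Omega$. There are also two metrics, equal near the lateral boundary and satisfying property 2 of Theorem 3, with the same DN map.*

*(c) For $\partial_t^2-\Delta_{\mathbb H^n}-\frac{(n-1)^2}{4}+q$ on hyperbolic space, the source-to-solution map on a half-space for all times $t\in\mathbb R$ does not determine a real smooth bounded $q$ at any point of the opposite open half-space.*

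Part (a) answers the question in [FO]. Part (b) shows that the optimal recovery asked for in [LSY] fails in general, even for a potential alone on a spherical shell.

These results are consistent with the positive theorems above: in our examples no light ray runs from the sources through the hidden region to the receivers. We make no claim about a fixed bounded domain with $T$ large, or about data that include the initial and final times.

### The idea

A potential oscillating in a null direction parallel to $\{z=0\}$ converts a small part of any passing wave into a high-frequency beam that never reaches $\mathcal O$. Further oscillating potentials redirect the beam, and a last one converts it back. Many such channels together imitate a prescribed small nonlocal operator. We choose this operator to cancel the difference between two sets of data.

The main analytic point is Lemma 6. It bounds the derivatives of the data in terms of the envelopes of these potentials, *independently of their carrier frequencies*. The remaining error can therefore be cancelled by another, much smaller layer, and the process converges in $C^\infty$.

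Cancelling an error by interacting oscillations is the idea behind Nash's iteration and convex integration [Na, DS], and our use of interpolation is as in the Nash–Moser method. Layers accumulating at a hypersurface also occur in counterexamples to unique continuation [AB]. The arrangement of sensors and emitters is reminiscent of active cloaking [Mi].

The only external results used are standard well-posedness, energy estimates, finite speed of propagation and propagation of singularities [Hö].

## 2. The main proposition

By a dilation we may assume $a=4$. Put $T_*=T+8$ and
$$\mathcal O_r=\{-r<t<T+r,\ z<r\}.$$
Pairings $\langle\cdot,\cdot\rangle$ are bilinear, unlabelled norms of operators are $L^2$ operator norms, and $C^s$ norms are uniform norms. We identify operators with their kernels. A kernel is *causal* if it is supported in $\{t-t'\ge|x-x'|\}$. On a bounded time interval, Schur's test bounds the operator norm of a causal kernel by a constant times its supremum.

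Consider $P=\Box_g+q$, where $g-g_0$ is compactly supported and $C^1$-small, $q$ is real and bounded with all derivatives, and $P=\Box$ for $z<1$. Let $G$ be its retarded solution operator, regarded as an operator on $L^2(\mathcal O_1)$. The transpose $G^t$ is the advanced solution operator. Let $G_0$ be the retarded operator for $\Box$, and put $S=G-G_0$.

Given constants $\mathbf C=(C_*,C_0,C_1,\dots)$ and $\nu_0\ge1$, write $P\in\mathcal P(\mathbf C,\nu_0)$ if the following conditions hold.

**(P1)** On $-1<t<T+1$, the forward and backward problems with zero Cauchy data satisfy $\|v\|_{H^1}\le C_*\|Pv\|_{L^2}$. This holds in $\mathbb R^n$, and in every half-space $\{z>z_0\}$, $0<z_0<1$, with zero Dirichlet data.

**(P2)** The kernel $S$ is smooth, and $\|S\|_{C^s(\mathcal O_1\times\mathcal O_1)}\le C_s\nu_0^{s+1}$ for all $s$.

**(P3)** With $r=1$, the kernel $S$ on $\mathcal O_r\times\mathcal O_r$ is supported in
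$$t-t'\ge\big(|y-y'|^2+(2r-z-z')^2\big)^{1/2}.\tag{1}$$

The right side of (1) is the travel time from $x'$ to $x$ by way of the plane $z=r$.

**Proposition 5.** *There are an integer $M_0$ and a nondecreasing function $N(M)\to\infty$, depending only on $n$, with the following property. Given $\mathbf C$ and an integer $M\ge M_0$, let $\nu_0$ be sufficiently large. Suppose that $P_1,P_2\in\mathcal P(\mathbf C,\nu_0)$ and $\|S_1-S_2\|_{C^0}\le\nu_0^{-M}$. Then there are real layers $w,w_*$ and a complex layer $w'$ such that*
$$L(P_1+w)=L(P_2+w_*),\qquad L(P_1+w')=L(P_2).$$
*They are supported in $\{1/4\le z\le1/2\}$ and have $C^{N(M)}$ norm at most $2/\nu_0$. The layer $w_*$ does not depend on $P_1,P_2$.*

Sections 3–6 prove this proposition.

**Conventions for Sections 3–6.** The parameter $\nu\ge\nu_0$ is large, and
$$d=d(\nu)=(\log\nu)^{-2}.$$
The letter $K$ denotes exponents that depend **only on $n$** and may change from line to line. Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $n,T,\mathbf C,M$ and on an order $s$ appearing in the estimate. They do not depend on $\nu,\nu_0,r$ or on the particular operators and potentials. Every fixed power of $1/d$ is $\lesssim\nu$. A quantity is *negligible* if it is $O(\nu^{-s})$ for every $s$.

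## 3. Gratings

Write covectors as $\xi=(\tau,\eta,\zeta)$. Let $\mathcal L$ consist of the subspaces
$$\{\tau=\zeta=0\}\qquad\text{and}\qquad\mathbb R(1,-\omega,0),\quad\omega\in\mathbb R^{n-1},\ |\omega|=1.$$
A *$\nu$-grating of size $b$* is a function $W$, bounded with all derivatives, for which there is $\Sigma\in\mathcal L$ such that
$$\|\partial_{v_1}\cdots\partial_{v_s}W\|_\infty\le A_sb\nu^s\qquad(s\ge0)\tag{2}$$
for all unit vectors $v_i$ annihilated by $\Sigma$. No quantitative bound is imposed on the other derivatives. The sequence $A_s$ is fixed once and for all. It is dictated by two fixed functions in Step 3 of Section 5.

Let $0<r\le1/2$. A potential $w$ is *$(\nu,r)$-admissible of size $b$* if it is a finite, possibly empty, sum of $\nu$-gratings $W_\alpha$ such that:

* their sizes $b_\alpha$ have sum at most $b$, and $b\le b_*$;
* their supports lie in $\mathcal O_{1/2}\cap\{z\ge r+d\}$ and have mutual distances at least $1/\nu$.

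Here $b_*>0$ is a small constant depending only on $n,T,C_*$.

For $P\in\mathcal P(\mathbf C,\nu_0)$ and admissible $w$, the operator $P+w$ satisfies (P1) with constant $2C_*$. Its retarded operator is
$$G[w]=\sum_{k\ge0}(-Gw)^kG.\tag{3}$$
On $\mathcal O_r\times\mathcal O_r$, the kernel $S[w]=G[w]-G_0$ solves the free wave equation in each variable. It is supported in (1), because $G$ is causal and $w$ is supported in $z\ge r$.

**Lemma 6.** *If $w$ is $(\nu,r)$-admissible, then for every $s$,*
$$\|S[w]\|_{C^s(\mathcal O_r\times\mathcal O_r)}\lesssim\nu^{s+K}.$$

*Proof.* **Step 1: a quantity preserved by all gratings.** On the null cone $\mathcal N$ define $\Phi(\xi)=-\zeta|\zeta|/\tau$, with $\Phi(0)=0$. For each $\Sigma\in\mathcal L$, this function has an extension $\Phi_\Sigma$ to all covectors that is invariant under translation by $\Sigma$. For $\Sigma=\{\tau=\zeta=0\}$, take
$$\Phi_\Sigma=-\frac{\tau\zeta|\zeta|}{\max(\tau^2,\zeta^2)}.$$
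For $\Sigma=\mathbb R(1,-\omega,0)$, put $p=\tau+\omega\cdot\eta$ and $\eta_\perp=\eta-(\omega\cdot\eta)\omega$, and take
$$\Phi_\Sigma=-\frac{2p\zeta|\zeta|}{p^2+|\eta_\perp|^2+\zeta^2}.$$
The last denominator equals $2p\tau$ on $\mathcal N$. In both formulas the value is zero when the denominator vanishes. Both are homogeneous of degree one and Lipschitz on the unit sphere of the displayed variables. Hence the $\Phi_\Sigma$ are uniformly Lipschitz.

Put $\kappa=d/(4T_*)$ and
$$\mathcal N^\pm=\{\xi\in\mathcal N:\mp\zeta\tau\ge\kappa\tau^2\},\qquad\Gamma^\pm=\{\xi:\operatorname{dist}(\xi,\mathcal N^\pm)\le c\kappa^2|\xi|\}.$$
On $\mathcal N^\pm$ we have $\pm\Phi\ge\kappa^2|\xi|/\sqrt2$. For a small fixed $c>0$ it follows that
$$\pm\Phi_\Sigma(\xi)\ge\tfrac12\kappa^2|\xi|\quad\text{on }\Gamma^\pm,\quad\text{for all }\Sigma\in\mathcal L.\tag{4}$$

**Step 2: localized propagators.** Let $E$ be the retarded fundamental solution of $\Box$. Fix $\chi\in C_c^\infty((-1,2T_*))$ equal to one near $[0,T_*]$. Fix a smooth function $\vartheta$ equal to zero on $(-\infty,1/2]$ and to one on $[1,\infty)$. Let $\mathsf E,\mathsf E^0,\mathsf E^\pm$ be the convolutions with
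$$\chi(t)E,\qquad\vartheta(2\nu t)\chi(t)E,\qquad\vartheta(\pm z/d)\chi(t)E,$$
and let $e,e^0,e^\pm$ be their symbols. With $\varrho=|(\eta,\zeta)|$,
$$e^0(\xi)=\int_0^\infty e^{-it\tau}\vartheta(2\nu t)\chi(t)\frac{\sin t\varrho}{\varrho}\,dt,$$
and $e$ is given by the same formula without $\vartheta$. Thus $e$ and $e^0$ are uniformly bounded. Integrate by parts, first splitting the sine into exponentials if $\varrho\ge1$. For $R\ge\nu$ this gives
$$|e^0(\xi)|\lesssim(\nu/R)^s\quad\text{if }\operatorname{dist}(\xi,\mathcal N)\ge R.\tag{5}$$

Since a time cutoff of $E$ has bounded Fourier transform,
$$\|\widehat{\psi E}\|_\infty\lesssim\|\psi\|_{C^{n+2}}\tag{6}$$
for $\psi$ supported in a fixed ball. In particular $|e^\pm|\lesssim\nu$. We claim that
$$|e^\pm(\xi)|\lesssim\nu|\xi|^{-s}\quad\text{if }\xi\notin\Gamma^\pm.\tag{7}$$

Let $Z$ run over the Lorentz generators and the dilation field $X\cdot\partial_X$. Each $ZE$ is a constant multiple of $E$. With $X^\flat=(-t,x)$,
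$$\mathcal Q(X,\xi):=\sum_Z\xi(Z_X)^2=|X^\flat\wedge\xi|^2+(\xi\cdot X)^2.$$
On the support of the kernel of $\mathsf E^\pm$ we have $|x|\le t\le2T_*$ and $\pm z\ge d/2$. Suppose that $\mathcal Q\le\theta^2|X|^2|\xi|^2$ at such a point. Then $\xi/|\xi|$ is within $O(\theta)$ of $\mathbb RX^\flat$, and $t-|x|=O(\theta|X|)$. So $\xi/|\xi|$ is within $O(\theta)$ of the line $\mathbb R(-|x|,x)\subset\mathcal N^\pm$.

Consequently $\mathcal Q\gtrsim d^6|\xi|^2$ if $\xi\notin\Gamma^\pm$. This bound persists on a $d^7$-neighbourhood of the support, to which we cut off. Now integrate by parts with $i\mathcal Q^{-1}\sum_Z\xi(Z)Z$, which fixes $e^{-i\xi\cdot X}$. Its transpose preserves the form $\psi E$, and gains a factor $|\xi|^{-1}$ at the cost of a power of $1/d$. Thus (6) gives (7).

**Step 3: truncating the series.** Multiply $S$ on both sides by a fixed cutoff that is supported in $\mathcal O_{3/4}$ and equals one on $\mathcal O_{1/2}$. It is then an operator on $L^2(\mathbb R^{1+n})$.

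In (3), substitute $G=\mathsf E+S$ and $w=\sum W_\alpha$, and expand into products. In each product containing a grating, make these replacements:

* replace $\mathsf E$ at the right end by $\mathsf E^+$;
* replace $\mathsf E$ at the left end by $\mathsf E^-$;
* replace $\mathsf E$ between two different gratings by $\mathsf E^0$.

By the support conditions, none of them changes the kernel on $\mathcal O_r\times\mathcal O_r$. For the last one, note that causally related points at distance at least $1/\nu$ have time separation greater than $1/(2\nu)$. We obtain an operator $\mathcal S$ on $L^2(\mathbb R^{1+n})$ that restricts to $S[w]$.

Let $k_0\ge1$ be an integer and $R=k_0\nu$. Let $\Pi_R$ be the Fourier projection to $|\xi|\le R$. Define $\mathcal S_{k_0}$ by discarding the products with more than $k_0$ gratings and truncating the remaining factors as follows:

* replace $S$ by $\Pi_RS\Pi_R$;
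* restrict $e^0$ to $\{\operatorname{dist}(\xi,\mathcal N)\le R\}$;
* restrict $e^\pm$ to $\Gamma^\pm\cup\{|\xi|\le R\}$;
* mollify each grating at scale $1/R$ along the annihilator of its subspace $\Sigma$.

For the mollification use a Schwartz kernel whose Fourier transform is supported in the unit ball and equals one near zero. The mollified grating has spectrum within distance $R$ of $\Sigma$.

By (P2), (2), (5) and (7), each factor changes in norm by $O(\nu k_0^{-s})$, with an additional factor $b_\alpha$ for $W_\alpha$. Before and after truncation, the two end factors have norm $O(\nu)$. The interior propagators have norm at most $C$, and the gratings have norm at most $Cb_\alpha$, where $C$ depends only on $n,T,C_*$. Choose $b_*$ so that $C^2b_*\le1/2$. Telescoping each product and summing gives
$$\|\mathcal S\|\lesssim\nu^3,\qquad\|\mathcal S-\mathcal S_{k_0}\|\lesssim\nu^3k_0^{-s}\quad\text{for all }s.\tag{8}$$

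**Step 4: the truncated series is band-limited.** Consider a truncated product with $1\le k\le k_0$ gratings, numbered from the right. Let $\Phi_j$ be the function $\Phi_\Sigma$ belonging to the $j$th grating. Apply the product to a function with spectrum in $\{|\xi|\ge\lambda\}$. We claim that after the $j$th grating the spectrum lies in
$$\{\Phi_j\ge\tfrac12\kappa^2\lambda-C'jR\},\tag{9}$$
where $C'$ depends only on $n$. This follows by induction from four observations.

* A truncated $\mathsf E^+$ at the right end gives the initial bound, by (4). A truncated $S$ there gives zero unless $\lambda\le R$, and then the bound holds trivially.
* A grating changes its own $\Phi_j$ by $O(R)$.
* A factor $\mathsf E$ does not enlarge the spectrum, and it occurs only when $\Phi_{j+1}=\Phi_j$. A truncated $\mathsf E^0$ restricts the spectrum to a set on which $|\Phi_{j+1}-\Phi_j|=O(R)$, because the two functions agree on $\mathcal N$.
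* An interior truncated $S$ gives zero unless the current lower bound is at most $O(R)$. Its output has spectrum in $|\xi|\le R$, so the lower bound decreases by at most $O(R)$.

At the left end, use (4) for $\mathsf E^-$, or the last observation for $S$. Every output frequency then satisfies $\kappa^2(|\xi|+\lambda)\lesssim k_0R$. Therefore
$$\mathcal S_{k_0}=\Pi_{R'}\mathcal S_{k_0}\Pi_{R'}\qquad\text{with }R'\lesssim d^{-2}k_0^2\nu.$$

By Bernstein's inequality, an operator $A=\Pi_{R'}A\Pi_{R'}$ has a kernel of $C^s$ norm $\lesssim(R')^{s+n+1}\|A\|$. Apply this to $\mathcal S_1$ and to $\mathcal S_{2^{j+1}}-\mathcal S_{2^j}$, and sum using (8). The result is $\|\mathcal S\|_{C^s}\lesssim\nu^{s+n+5}$. ∎

## 4. The error as an operator on a hyperplane

Let $P_1,P_2\in\mathcal P(\mathbf C,\nu_0)$ and let $w_1,w_2$ be $(\nu,r)$-admissible. In this section and the next, $G_i=G_0+S_i$ denotes the retarded operator of $P_i+w_i$, restricted to $\mathcal O_r$. Assume that
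$$D=G_1-G_2\quad\text{satisfies}\quad\|D\|_{C^0(\mathcal O_r\times\mathcal O_r)}\le\epsilon:=\nu^{-M}.\tag{10}$$
Put
$$z_0=r-3d,\qquad r_+=r-7d,\qquad\sigma=d^2/T_*,$$
and assume $r_+\ge1/4$. Define
$$\mathcal K=\{(Y,Y'):-r+5d\le t'\le t\le T+r-5d,\quad t-t'-|y-y'|\ge\sigma\}.$$

**Lemma 7.** *There is a smooth kernel $B(Y,Y')$, supported in $\mathcal K$, with $\|B\|_{C^s}\lesssim\epsilon\nu^{s+K}$ for all $s$, such that*
$$\langle Df,f'\rangle=\langle Bu(\cdot,z_0),u'(\cdot,z_0)\rangle,\qquad u=G_1f,\quad u'=G_1^tf',\tag{11}$$
*for all $f,f'\in C_c^\infty(\mathcal O_{r_+})$. If $w_1,w_2$ are real, so is $B$.*

*Proof.* Use Lemma 6 and the interpolation inequality $\|D\|_{C^s}\lesssim\|D\|_{C^0}^{1-s/s'}\|D\|_{C^{s'}}^{s/s'}$, with $s'$ large depending on $s$ and $M$. This gives
$$\|D\|_{C^s}\lesssim\epsilon\nu^{s+1}.\tag{12}$$

Let $v$ be a smooth free wave in $z\le z_0$ that vanishes near the initial time. Its even extension across $z=z_0$ satisfies $\Box\tilde v=2\partial_zv(\cdot,z_0)\,\delta(z-z_0)$. Hence, for $f'$ with bounded support in $z\le z_0$,
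$$\langle v,f'\rangle=2\langle\partial_zv(\cdot,z_0),(G_0^tf')(\cdot,z_0)\rangle.$$
There is also a time-reversed version of this formula. Define kernels on $z=z'=z_0$ by
$$R=2\partial_{z'}S_1,\qquad R'=2\partial_zS_1,\qquad D_0=4\partial_z\partial_{z'}D.$$
Put $u_0=G_0f$ and $u_0'=G_0^tf'$. Applying the two formulas to $S_1$ and $D$ gives the following identities for traces on $z=z_0$:
$$u=(1+R)u_0,\qquad u'=(1+R')^tu_0',\qquad\langle Df,f'\rangle=\langle D_0u_0,u_0'\rangle.\tag{13}$$
By (1), $R$ and $R'$ are causal and delay by at least $6d$. They are therefore nilpotent, so $1+R$ and $1+R'$ have causal inverses.

We need a polynomial bound for these inverses. Let $\psi(Y)$ be smooth, with bounded support, and zero near $t=-r$. Solve $(P_1+w_1)v=0$ in $z>z_0$, with boundary value $\psi$ and zero initial data. By (P1), $\|v\|_{H^1}\lesssim\|\psi\|_{H^2}$.

Extend $v$ smoothly to $z<z_0$, keeping its support bounded and away from the initial time. Put $F=(P_1+w_1)v$, which is supported in $z\le z_0$. The first identity in (13) applies to this source and gives
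$$(1+R)^{-1}\psi=(G_0F)|_{z=z_0}.$$
Choose $\chi(z)$ equal to one for $z\le z_0+d$ and to zero for $z\ge z_0+2d$. Then $G_0F=\chi v-G_0[\Box,\chi]v$. Since $G_0$ maps $L^2$ to $H^1$, the trace theorem yields
$$\|(1+R)^{-1}\psi\|_{L^2}\lesssim d^{-2}\|\psi\|_{H^2}.\tag{14}$$

Write $(1+R)^{-1}=1+\tilde R$, so that $\tilde R=-R+R(1+R)^{-1}R$. Derivatives of the last kernel fall only on the two outer factors. Lemma 6 and (14) therefore give $\|\tilde R\|_{C^s}\lesssim\nu^{s+K}$. Time reversal gives the same bound for $(1+R')^{-1}-1$.

Finally set
$$B=\chi_1(t)\,(1+R')^{-1}D_0(1+R)^{-1}\chi_1(t'),$$
where the cutoff $\chi_1$ equals one on $[-r_+,T+r_+]$ and is supported in $[-r+5d,T+r-5d]$. The bounds follow from (12) and the bounds on the inverses. By (1), $D_0$ is supported in $t-t'-|y-y'|\ge\sigma$, and composition with causal operators preserves this property. Identity (11) follows from (13), since by causality only the times $-r_+\le t'\le t\le T+r_+$ contribute. ∎

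## 5. Cancelling the error

**Proposition 8.** *There are $M_0$ and $N(M)\to\infty$ depending only on $n$, and thresholds $\nu_*(M)$ depending also on $T$ and $\mathbf C$, such that the following holds. In the setting of Section 4, let $M\ge M_0$ and $\nu\ge\nu_*(M)$, and let $w_1,w_2$ have size $b\le b_*-1/\nu$. Put $\nu_+=\nu^{1+1/M}$.*

*Then there are $(\nu_+,r_+)$-admissible potentials $w_1^+,w_2^+$ of size $b+1/\nu$ such that*
$$\|w_i^+-w_i\|_{C^{N(M)}}\le1/\nu,\qquad\|D^+\|_{C^0(\mathcal O_{r_+}\times\mathcal O_{r_+})}\le\nu_+^{-M-1}.$$
*Here $D^+$ is the difference of the retarded operators of $P_i+w_i^+$. There are two versions.*

* *Complex version: $w_2^+=w_2$.*
* *Real version: if $w_1,w_2$ are real, then $w_1^+,w_2^+$ are real and $w_2^+-w_2$ depends only on $M,\nu,r$.*

*Proof.* Set
$$\mu=\nu^{1+1/(2M)},\qquad\delta=\epsilon^{1/(4n)},\qquad\Lambda=\nu^Q.$$
We will choose $Q\ge3$ and then $M_0\ge2$, both depending only on $n$. The exponents $K$ are independent of these choices. Throughout, $\nu$ is as large as needed in terms of $M$. A quantity that is $\lesssim\nu^K(\nu/\mu)^s$ for every $s$ is negligible.

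Fix $\beta\in C_c^\infty((-2,2);[0,1])$ equal to one on $[-1,1]$. Fix a real even Schwartz function $\phi$ on $\mathbb R$ whose Fourier transform is supported in $[-1,1]$ and equals one near zero.

**Step 1: broken light rays.** In the variables $(t',Y-Y')$, the set $\mathcal K$ is compact. Choose points $(t_\alpha,Y_\alpha)$ in it, with $1\le\alpha\le J\lesssim d^{-K}$, and a partition of unity $\psi_\alpha$ on $\mathcal K$ subordinate to the balls of radius $\sigma^3$ about these points. We can arrange $\|\psi_\alpha\|_{C^s}\lesssim\sigma^{-3s}$. Put $B_\alpha=\psi_\alpha B$, so that
$$\|B_\alpha\|_{C^s}\lesssim\epsilon\nu^{s+K}.\tag{15}$$

For each $\alpha$ there is a basis $v_{\alpha j}=(1,\omega_{\alpha j})$, $1\le j\le n$, of $\mathbb R^n$, with $|\omega_{\alpha j}|=1$, such that
$$Y_\alpha=\sum_js_{\alpha j}v_{\alpha j},\qquad s_{\alpha j}\ge\sigma/n,\qquad\|\mathbf v_\alpha^{-1}\|\lesssim1/\sigma.\tag{16}$$
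Here $\mathbf v_\alpha$ is the matrix with columns $v_{\alpha j}$.

To see this, let $\omega_j^0$ be the vertices of a regular simplex inscribed in the unit sphere of $\mathbb R^{n-1}$. The vectors $(1,\omega_j^0)$ form a basis with mean $(1,0)$. Apply the Lorentz boost that takes $(1,0)$ to a positive multiple of $Y_\alpha=(\hat t,\hat y)$. This boost and its inverse have norm
$$\theta=\Big(\frac{\hat t+|\hat y|}{\hat t-|\hat y|}\Big)^{1/2}\lesssim\sigma^{-1/2}.$$
The images of the basis vectors have the form $\theta_jv_{\alpha j}$ with $\theta^{-1}\le\theta_j\le\theta$. Then $s_{\alpha j}=(\hat t^2-|\hat y|^2)^{1/2}\theta_j/n$, and (16) follows.

For general $(Y,Y')$, write $Y-Y'=\sum s_jv_{\alpha j}$ and put $t_j=t'+s_1+\dots+s_j$ for $0\le j\le n$. When all $s_j>0$, these are the times of the vertices of a broken light ray from $Y'$ to $Y$. Let $t_{\alpha j}$ be their values at $(t_\alpha,Y_\alpha)$, and define
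$$\beta_{\alpha j}(t)=\beta\big(8n(t-t_{\alpha j})/\sigma\big),\qquad\Theta_\alpha(Y,Y')=\prod_{j=0}^n\beta_{\alpha j}(t_j).$$
For fixed $\alpha$, the supports of the $\beta_{\alpha j}$ occur in increasing order and are separated by at least $\sigma/(2n)$. On $\operatorname{supp}\Theta_\alpha$ all $s_j$ are therefore positive, and $|y-y'|\le t-t'\le T_*$. On $\operatorname{supp}B_\alpha$ we have $t_j-t_{\alpha j}=O(\sigma^2)$, so $\Theta_\alpha=1$ there.

**Step 2: separating variables.** Periodize $B_\alpha(Y,\cdot)$ with period $4T_*$ in each variable. This does not change it on $\operatorname{supp}\Theta_\alpha$. Expand it in the real basis of sines and cosines $e_l(Y')$, and keep the frequencies of modulus at most $\mu$. Mollify the coefficients in $Y$ at scale $1/\mu$, using $\phi$ in each variable. Call the resulting coefficients $c_{\alpha l}(Y)$. They are $O(\epsilon\nu^K)$, and they are real if $B$ is real.

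By (15), the kernel
$$B_\alpha^\sharp(Y,Y')=\Theta_\alpha(Y,Y')\sum_lc_{\alpha l}(Y)e_l(Y')\tag{17}$$
differs negligibly from $B_\alpha$, in supremum norm and hence in operator norm. We call the pairs $(\alpha,l)$ *channels*. There are $O(\nu^K)$ channels.

**Step 3: the new gratings.** We place different $\alpha$ on interleaved sets of heights. Put
$$\chi_\alpha(z)=\sum_{z_*}\beta\big(8J\mu(z-z_*)\big),$$
where the sum is over $z_*\in\mu^{-1}(\mathbb Z+\alpha/J)$ with $|z_*-z_0|\le2d$. The supports of different $\chi_\alpha$ are separated by at least $1/(2J\mu)$. On $|z-z_0|\le d$, the function $\chi_\alpha^{n+1}$ agrees with a $1/\mu$-periodic function of mean
$$m_J=(8J)^{-1}\int\beta^{n+1}.$$

Let $\rho(z)=\mu\phi(\mu(z-z_0))$. For numbers $\lambda_{\alpha l}\in[\Lambda,2\Lambda]$ to be chosen in Step 4, define the amplitudes
$$\begin{aligned}
a_{\alpha l0}&=\delta\,\chi_\alpha(z)\beta_{\alpha0}(t)e_l(Y),\\
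a_{\alpha lj}&=\delta\,\chi_\alpha(z)\beta_{\alpha j}(t)\qquad(0<j<n),\\
a_{\alpha ln}&=\Big(\frac{-2i\lambda_{\alpha l}}{\delta}\Big)^n\frac{|\det\mathbf v_\alpha|}{m_J}\,\rho(z)\chi_\alpha(z)\beta_{\alpha n}(t)c_{\alpha l}(Y).
\end{aligned}$$
Put $\varphi_{\alpha j}=t-\omega_{\alpha j}\cdot y$ for $1\le j\le n$, and $\varphi_{\alpha0}=\varphi_{\alpha,n+1}=0$. Define
$$U_{\alpha lj}=a_{\alpha lj}\exp\big(i\lambda_{\alpha l}(\varphi_{\alpha,j+1}-\varphi_{\alpha j})\big),\qquad0\le j\le n.$$
In the complex version set
$$p=\sum_{\alpha,l}\sum_{j<n}U_{\alpha lj},\qquad h=\sum_{\alpha,l}U_{\alpha ln},\qquad w_1^+=w_1+p+h,\qquad w_2^+=w_2.$$
In the real version set
$$p=2\operatorname{Re}\sum_{\alpha,l}\sum_{j<n}U_{\alpha lj},\qquad h=\operatorname{Re}\sum_{\alpha,l}U_{\alpha ln},\qquad w_1^+=w_1+p+h,\qquad w_2^+=w_2+p.$$

For fixed $(\alpha,j)$, the differentials of the phases lie in a single member of $\mathcal L$. This is a null line if $j=0$ or $j=n$, and it is $\{\tau=\zeta=0\}$ otherwise.

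Each amplitude is a constant times at most four factors. Each factor is a rescaled copy of $\beta$ or $\phi$, a disjoint sum of such copies, a sine or cosine, or a bounded function mollified with $\phi$. All inverse length scales involved are at most $\nu_+$; in particular $8J\mu\le\nu_+$. By the Leibniz rule, $\sum_lU_{\alpha lj}$ and its real part satisfy (2) at scale $\nu_+$, with constants $A_s$ depending only on $n,\beta,\phi$. This is our choice of the sequence $A_s$.

The total sizes of the gratings in $p$ and in $h$ are, respectively,
$$O(\nu^K\delta)\qquad\text{and}\qquad O(\nu^K\epsilon\Lambda^n\delta^{-n})=O(\nu^K\Lambda^n\epsilon^{3/4}).\tag{18}$$
Their $C^N$ norms satisfy the same bounds multiplied by $\Lambda^N$. Take $N(M)=\lfloor M/(8nQ)\rfloor$. If $M_0$ is large, the required bounds on sizes and increments follow.

The new supports lie in $\mathcal O_r\cap\{r-6d\le z\le r-d/2\}$. They are separated from each other and from the old supports by at least $1/\nu_+$. Thus $w_i^+$ is $(\nu_+,r_+)$-admissible.

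**Step 4: choosing the carrier frequencies.** A *word* is a nonempty list of at most $8n$ factors $U_{\alpha lj}$ or $\overline{U_{\alpha lj}}$. Let $k_{\alpha lj}$ be the number of occurrences of $U_{\alpha lj}$ minus the number of occurrences of its conjugate. The total frequency of the word is
$$\sum_{\alpha,l}\lambda_{\alpha l}\sum_{j=1}^n(k_{\alpha l,j-1}-k_{\alpha lj})\,d\varphi_{\alpha j}.$$
Call the word *balanced* if $k_{\alpha lj}$ is independent of $j\in\{0,\dots,n\}$ in every channel.

If a word is unbalanced, (16) shows that one of the inner sums has norm $\gtrsim\sigma$. Choose the $\lambda_{\alpha l}$ independently and uniformly in $[\Lambda,2\Lambda]$. The probability that this word has total frequency less than $\nu^3$ in norm is $O(\nu^3/(\sigma\Lambda))$. There are $O(\nu^K)$ words. For $Q$ large we can therefore fix the $\lambda_{\alpha l}$ so that
$$\text{every unbalanced word has total frequency of norm at least }\nu^3.\tag{19}$$
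None of the choices defining $p$ involves $B$. So $p$ depends only on $M,\nu,r$.

**Step 5: reduction to test functions.** By Lemma 6, $\|D^+\|_{C^s}\lesssim\nu_+^{s+K}$, and $\nu_+\le\nu^{3/2}$.

Choose two smooth bump functions supported in $\{|X|<1,\ z<0,\ \pm t>0\}$, with integral one and vanishing moments of orders $1,\dots,s_0-1$. Given $X,X'\in\mathcal O_{r_+}$, rescale them to length $\nu^{-2}$, preserving the integral, and translate them to $X$ and $X'$. With suitable signs we obtain $f',f\in C_c^\infty(\mathcal O_{r_+})$. For $s_0$ large depending on $M$, Taylor's formula gives
$$|D^+(X,X')-\langle D^+f,f'\rangle|\lesssim\nu^{-2s_0}\nu_+^{s_0+K}\le\epsilon\nu^{-4}.$$
Since $\nu_+^{-M-1}\ge\epsilon\nu^{-3}$, it suffices to prove
$$|\langle D^+f,f'\rangle|\lesssim\epsilon\nu^{-4}.\tag{20}$$

Call a function $v$ *slow* if $\|v\|_{H^s(\mathcal O_r)}\lesssim\nu^{2s+K}$ for all $s$. The functions $f$, $f'$, $u=G_1f$ and $u'=G_1^tf'$ are slow. By Lemma 6, $S_1$ and $S_1^t$ send functions of $L^2$ norm $O(\nu^K)$ to slow functions.

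**Step 6: unbalanced terms.** For a word $U_1,\dots,U_k$, consider
$$\langle U_kG_1U_{k-1}\cdots G_1U_1u,u'\rangle,$$
and expand every displayed $G_1$ as $G_0+S_1$. In each resulting term, the factors $S_1$ cut the word into consecutive *segments*. We claim that the term is negligible if any segment is unbalanced.

Absorb the factors on either side of that segment into functions $v$ and $v'$. These are slow by Step 5. Move all exponentials in the segment to the left. This replaces each $G_0$ by an operator $e^{-i\xi\cdot X}G_0e^{i\xi\cdot X}$. On functions vanishing near the initial time, such an operator commutes with derivatives. It is therefore bounded on each $H^s$ of the time slab, uniformly in $\xi$.

For $M_0$ large, the amplitudes have $C^s$ norms $O(\nu^{2s})$, and they vanish near $\partial\mathcal O_r$. The term thus has the form $\int e^{i\xi_*\cdot X}F(X)\,dX$, with $\|F\|_{W^{s,1}}\lesssim\nu^{2s+K}$. By (19), $|\xi_*|\ge\nu^3$. Integration by parts proves the claim.

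**Step 7: expanding the new error.** Let $\tilde G_i=(1+G_ip)^{-1}G_i$. The retarded operator of $P_1+w_1^+$ is
$$\tilde G_1-\tilde G_1h\tilde G_1+O(\|h\|_\infty^2).$$

In the real version, $p$ has been added to both operators, and
$$\tilde G_1-\tilde G_2=(1+G_1p)^{-1}D(1+pG_2)^{-1}=D+O(\epsilon\|p\|_\infty).$$
Thus the interactions of $p$ with itself, which need not be small compared with $\epsilon$, cancel in the difference.

In the complex version,
$$\tilde G_1-G_2=D+\sum_{k\ge1}(-G_1p)^kG_1.$$
The words here contain no conjugates and no factors with $j=n$, so every segment is unbalanced. When paired with $f,f'$, the terms with $k\le8n$ are negligible. The rest is $O(\nu^K\delta^{8n})=O(\nu^K\epsilon^2)$.

In both versions, expand $\langle\tilde G_1h\tilde G_1f,f'\rangle$ in powers of $p$. By (18), the terms of degree greater than $n$ contribute $O(\nu^K\epsilon\Lambda^n\delta)$. The other terms have one factor with $j=n$ and at most $n$ further factors.

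The segment containing the factor with $j=n$ can be balanced only if it consists of $U_{\alpha l0},\dots,U_{\alpha ln}$ for a single channel, or of their conjugates. It is then the whole word. Since $G_0$ is causal and the time windows are ordered, only one order of these factors gives a nonzero operator. The surviving terms are
$$\mathcal T_{\alpha l}=(-1)^n\langle U_{\alpha ln}G_0U_{\alpha l,n-1}\cdots G_0U_{\alpha l0}u,u'\rangle.$$
In the real version, $\mathcal T_{\alpha l}$ denotes instead the average of this expression and the same expression with all the $U$'s conjugated. We have shown that
$$\langle D^+f,f'\rangle=\langle Df,f'\rangle-\sum_{\alpha,l}\mathcal T_{\alpha l}+O\big(\epsilon\nu^K(\Lambda^n\delta+\Lambda^{2n}\epsilon^{1/2})\big).\tag{21}$$

**Step 8: evaluating the surviving terms.** Fix a channel and omit its indices. The operator in $\mathcal T$ is
$$(-1)^na_n\mathsf G_na_{n-1}\cdots\mathsf G_1a_0,\qquad\mathsf G_j=e^{-i\lambda\varphi_j}G_0e^{i\lambda\varphi_j}.$$
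Here $\mathsf G_j$ is the retarded inverse of $\Box+2i\lambda\partial_{v_j}$. Put
$$I_jF(Y,z)=\int_0^\infty F(Y-sv_j,z)\,ds.$$
For $F$ vanishing near the initial time,
$$2i\lambda\mathsf G_jF=I_jF-\mathsf G_j\Box I_jF.$$
This first gives $\|\mathsf G_jF\|_{H^s}\lesssim\lambda^{-1}\|F\|_{H^{s+2}}$ on the time slab. Inserting this bound in the same identity gives
$$\|2i\lambda\mathsf G_jF-I_jF\|_{H^s}\lesssim\lambda^{-1}\|F\|_{H^{s+4}}.$$
Replace each $\mathsf G_j$ by $(2i\lambda)^{-1}I_j$. This uses at most $4n$ derivatives of $u$ and of the amplitudes. The total error over all channels is $O(\epsilon\nu^K/\Lambda)$.

In the resulting iterated integral, substitute $Y'=Y-\sum s_jv_j$, so that $dY'=|\det\mathbf v_\alpha|\,ds$. The constants in $a_n$ cancel $(-1)^n\delta^n(2i\lambda)^{-n}$ and the Jacobian. The time cutoffs multiply to $\Theta_\alpha$. By (17), summing over $l$ gives
$$\frac1{m_J}\int\rho(z)\chi_\alpha(z)^{n+1}\langle B_\alpha^\sharp u(\cdot,z),u'(\cdot,z)\rangle\,dz.\tag{22}$$
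In the real version the conjugate words give the same expression, because $B_\alpha^\sharp$ is real. We may replace $B_\alpha^\sharp$ by $B_\alpha$ at negligible cost.

**Step 9: averaging in $z$.** For $|z-z_0|<3d$, put
$$F_\alpha(z)=\langle B_\alpha u(\cdot,z),u'(\cdot,z)\rangle.$$
In this range both $u$ and $u'$ satisfy $\partial_z^2v=(\partial_t^2-\Delta_y)v$. When differentiating $F_\alpha$, use this equation until at most one $z$-derivative remains on each of $u$ and $u'$. Move all tangential derivatives onto $B_\alpha$. By (15) and the trace theorem,
$$|F_\alpha^{(s)}|\lesssim\nu^{s+K}.\tag{23}$$

The function $\rho$ is negligible for $|z-z_0|\ge d/2$. So in (22) we may multiply $F_\alpha$ by $\beta(2(z-z_0)/d)$, which preserves (23). We may then replace $\chi_\alpha^{n+1}$ by the Fourier series of its periodic extension. Its coefficients are bounded by one, and its constant term is $m_J$.

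The constant term contributes $F_\alpha(z_0)+O(\nu^K(\nu/\mu)^s)$ to (22). For $k\ne0$, the function $\rho(z)e^{2\pi ik\mu z}$ has spectrum in $|\zeta|\ge5|k|\mu$. By (23), its contribution is $O(\nu^K(\nu/(|k|\mu))^s)$. Hence (22) equals $F_\alpha(z_0)$ up to a negligible error.

By Lemma 7, $\sum_\alpha F_\alpha(z_0)=\langle Df,f'\rangle$. The two leading terms in (21) therefore cancel, and
$$|\langle D^+f,f'\rangle|\lesssim\epsilon\nu^K\big(\nu^{-Q}+\nu^{nQ-M/(4n)}+\nu^{2nQ-M/2}\big).$$
Choosing $Q$ large and then $M_0$ large proves (20). ∎

## 6. Proof of Proposition 5

Enlarge $\nu_*(M)$ so that $\nu_*(M)\ge e^M$. Then $\nu_+\ge e\nu$ in Proposition 8.

Start with the given $M$, with $\nu=\nu_0\ge\nu_*(M)$, and with $r=1/2$ and $w_1=w_2=0$. Apply Proposition 8 repeatedly, always in the same version. After each step, replace $M$ by $M+1$ if the new value of $\nu$ is at least $\nu_*(M+1)$. Otherwise leave $M$ unchanged. In either case (10) holds at the next step.

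The successive scales satisfy $\nu_k\ge e^k\nu_0$. For large $\nu_0$ we therefore have
$$\sum_k7d(\nu_k)\le\frac14,\qquad\sum_k\frac1{\nu_k}\le\frac2{\nu_0}\le b_*.$$
So $r$ stays at least $1/4$, the sizes stay below $b_*$, and the process never stops.

Since $\nu_k\to\infty$, the exponents $M$, and hence $N(M)$, tend to infinity. The two sequences of potentials thus converge in every $C^N$ norm. Their limits have the stated supports and bounds. By (3), the retarded operators converge in operator norm. Their difference on $\mathcal O\times\mathcal O$ tends to zero, so the limiting source-to-solution maps are equal.

In the complex version the second potential remains zero. In the real version it depends only on the sequence of parameters $(M,\nu,r)$, which does not depend on $P_1,P_2$. ∎

## 7. Proofs of Theorems 1 and 2

**Lemma 9.** *Let $(\gamma,V)$ range over a bounded set of real coefficients in $C_c^\infty(\{z>4\})$, and let $P=\Box_{g_0+\varepsilon\gamma}+V$. For all sufficiently small $\varepsilon$, the kernels $S=G-G_0$ on $\mathcal O_4\times\mathcal O_4$ have uniformly bounded supports, are uniformly bounded in every $C^s$, and are supported in (1) with $r=4$.*

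*Proof.* The perturbations are supported in a fixed compact set $\mathsf K\subset\{z\ge4+2c\}$, with $c>0$. We have
$$S=-G_0(P-\Box)G.$$
A signal contributing to $S(X,X')$ must pass through $\mathsf K$. It therefore travels a distance of at least $(|y-y'|^2+(8+4c-z-z')^2)^{1/2}$. Its speed is at most $1+O(|\varepsilon|)$ and its travel time is at most $T_*$. This proves both support statements for small $\varepsilon$.

Consider a null geodesic that starts in $\mathcal O_{4+c}$ and reaches $\mathsf K$ before time $T+4+c$. Initially it is a straight line with $dz/dt\ge c'>0$. For small $\varepsilon$, it keeps $dz/dt\ge c'/2$ up to that time.

Let $f$ be a compactly supported distribution in $\mathcal O_{4+c}$. By elliptic regularity and propagation of singularities [Hö, Theorem 26.1.1], the wave front set of $(P-\Box)Gf$ in this time range lies over $\mathsf K$ and satisfies $-\zeta/\tau>0$. The operator $G_0$ propagates these singularities forward along lines on which $z$ increases. Hence $Sf$ is smooth in $\mathcal O_{4+c}$.

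The corresponding microlocal estimates give $\|Sf\|_{H^s}\le C_s\|f\|_{H^{-s}}$ on compact subsets, for every $s$. Their constants are locally uniform in the coefficients in the $C^\infty$ topology; see [Va, §2.7]. Our family of coefficients is precompact, so the kernel bounds are uniform. ∎

**Proof of Theorem 2.** Take $P_1=P$ and $P_2=\Box$. By Lemma 9 and the energy estimate, both lie in $\mathcal P(\mathbf C,1)$, with $\mathbf C$ independent of small $\varepsilon$. The formula $S_1=-G_0(P-\Box)G$ shows that $S_1\to0$ in distributions as $\varepsilon\to0$. By the uniform bounds, $\|S_1\|_{C^0}\to0$.

Choose $M$ with $N(M)\ge N$, then a sufficiently large $\nu_0>2/\theta$, and finally $\varepsilon$ small. Proposition 5 applies. ∎

For large potentials, we first make the difference of the data small by adding a common barrier. Fix $\varrho\in C_c^\infty((2,4);[0,1])$ equal to one on an open interval $I$. Put $q_m=m^2\varrho(z)$. Let $H_m$ and $G_m$ be the retarded operators of $\Box+q_m$ and $\Box+V+q_m$.

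The barrier is nonnegative and independent of time, so it can be included in the energy. Thus (P1) holds uniformly in $m\ge1$ and $V\in\mathcal V$. Likewise $H_m$ and $G_m$ are uniformly bounded on $L^2$ of any fixed time slab.

**Lemma 10.** *For all $s,k$, uniformly in $V\in\mathcal V$,*
$$\|G_m-H_m\|_{C^s(\mathcal O_1\times\mathcal O_1)}\le C_{s,k}m^{-k},\qquad\|H_m-G_0\|_{C^s(\mathcal O_1\times\mathcal O_1)}\le C_sm^{4(s+n+1)}.$$

*Proof.* Work on $\mathcal O_4$, and let $S$ be the kernel of Lemma 9 for $\Box+V$. The resolvent identities give
$$G_m-H_m=(1-G_mq_m)S(1-q_mH_m)=(1-H_mq_m)S(1-q_mG_m).$$
Substituting the first formula into the second, we obtain
$$G_m-H_m=(1-H_mq_m)S^\sharp(1-q_mH_m),\qquad S^\sharp=S-Sq_m(1-G_mq_m)S.\tag{24}$$
The kernel $S^\sharp$ is causal, has bounded support, and solves the free wave equation in each variable. All its $C^s$ norms are $O(m^4)$, with an exponent independent of $s$.

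We claim the following. Let $v$ be a free wave in $\mathcal O_4$ that vanishes near the initial time, and suppose all its $H^s$ norms are $O(m^4)$. Then $U=(1-H_mq_m)v$ is $O(m^{-\infty})$ in every $H^s(\mathcal O_2)$.

Indeed, $(\Box+q_m)U=0$. Derivatives in $Y$ commute with $H_m$ and $q_m$, so all $Y$-derivatives of $U$ are $O(m^6)$ in $L^2$. For $z\in I$,
$$(-\partial_z^2+m^2)U=-\Box_YU,\qquad\Box_Y=\partial_t^2-\Delta_y.$$
Multiply by $\overline U$ times a squared cutoff in $z$ and integrate. For intervals $I'\Subset I''\subset I$, this gives
$$\|\partial_zU\|_{L^2(z\in I')}+m\|U\|_{L^2(z\in I')}\le C\big(\|U\|_{L^2(z\in I'')}+\|\Box_YU\|_{L^2(z\in I'')}\big).$$
The same inequality holds for all $Y$-derivatives of $U$. Iterating on nested intervals shows that $U$, $\partial_zU$ and all their $Y$-derivatives are $O(m^{-\infty})$ for $z$ in a fixed $I'\Subset I$.

Let $\chi(z)$ equal one to the left of $I'$ and zero to its right. Then $\chi U=H_m[\Box,\chi]U$, so all $Y$-derivatives of $\chi U$ are $O(m^{-\infty})$. In $z<2$, the equation $\partial_z^2U=\Box_YU$ controls the remaining derivatives. This proves the claim.

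Apply the claim in the first variable of $S^\sharp$ and its derivatives. Then apply its time reversal in the second variable. By (24), this proves the first estimate.

For the second estimate, write
$$H_m-G_0=\sum_{j=1}^{2k-1}(-G_0q_m)^jG_0+(G_0q_m)^kH_m(q_mG_0)^k,\qquad k=s+n+1.$$
Each $G_0$ gains one derivative. So the last term maps $H^{-k}$ to $H^k$, locally in time, with norm $O(m^{4k})$. The $j$th term is $m^{2j}$ times a fixed kernel. That kernel is smooth for $z,z'<2$, by the wave front argument in Lemma 9. Its derivatives are bounded on $\mathcal O_1\times\mathcal O_1$, by finite speed of propagation and translation invariance in $Y$. ∎

**Proof of Theorem 1.** Put
$$P_1=\Box+V+q_m,\qquad P_2=\Box+q_m,\qquad\nu_0=m^{4(n+1)}.$$
By Lemma 10 and finite speed of propagation, both operators lie in $\mathcal P(\mathbf C,\nu_0)$, with $\mathbf C$ independent of $m$ and $V\in\mathcal V$. For large $m$ we also have $\|S_1-S_2\|_{C^0}\le\nu_0^{-M_0}$. Apply Proposition 5, and take $w_V=q_m+w$ and $q_*=q_m+w_*$. ∎

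## 8. Proofs of Theorem 3 and Corollary 4

We return to a general value of $a$.

**Proof of Theorem 3.** Choose $0<a<z(X_0)$. Let $\gamma=\psi\,dy_1^2$, where $\psi\ge0$ is smooth, supported near $X_0$, and equal to $1+(z-z(X_0))^3$ in a smaller neighbourhood.

Near $X_0$, the metric $g_0+\varepsilon\gamma$ is the product of a flat factor and the surface
$$dz^2+F(z)^2dy_1^2,\qquad F=(1+\varepsilon\psi)^{1/2}.$$
For $\varepsilon>0$, the curvature $-F''/F$ of this surface has nonzero derivative at $X_0$. Such a product is not conformally flat: its Cotton tensor (if $n=2$) or Weyl tensor (if $n\ge3$) does not vanish identically near $X_0$.

Choose $z_1>a$ with $\operatorname{supp}\gamma\subset\{z<z_1\}$. Apply Theorem 2 with $V=0$ on the longer time interval $(-z_1-4,T+1)$. We obtain
$$P_1=\Box_{\hat g_1}+w,\qquad P_2=\Box_{\hat g_2}+q_*,\qquad\hat g_1=g_0+\varepsilon\gamma,\quad\hat g_2=g_0.$$
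These operators have the same data, and their coefficients are real and as close to those of $\Box$ as we wish in any given $C^{N'}$ norm.

We now absorb the potentials into conformal factors. With $\vartheta$ as in Section 3, put
$$u_0=\vartheta(t-z+z_1+2)\,\vartheta(z+2),\qquad f=\Box u_0.$$
The source $f$ is supported in $\{-3/2\le z\le-1,\ t\ge-z_1-3\}$. Let $u_i$ be the retarded solution of $P_iu_i=f$. By finite speed of propagation, the equality of the data applies to $f$. Thus $u_1=u_2$ for $z<0$ and $t\le T$.

Put $\omega_i=1+u_i-u_0$. For $t\ge0$ we have $u_0=1$ wherever $P_i\ne\Box$. Consequently
$$P_i\omega_i=(P_i-\Box)(1-u_0)=0\qquad(0\le t\le T).$$
Moreover $P_i(u_i-u_0)=-(P_i-\Box)u_0$. Local energy estimates therefore make $\|\omega_i-1\|_{C^N}$ arbitrarily small, and in particular $\omega_i>0$.

Define $g_i=\omega_i^{4/(n-1)}\hat g_i$. Since $P_i\omega_i=0$, the standard conformal identity reads
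$$\Box_{g_i}v=\omega_i^{-(n+3)/(n-1)}P_i(\omega_iv).$$
On $\mathcal O$ we have $\omega_1=\omega_2$. Hence $g_1=g_2$ there, and $L(\Box_{g_1})=L(\Box_{g_2})$. ∎

**Proof of Corollary 4.** For (a) and (b), use convexity to choose coordinates with $\overline{\Omega_1}\subset\{z<0\}$ and $z(x_0)>a>0$.

(a) Apply Theorem 2 with $\gamma=0$ and $V(X_0)\ne0$.

(b) Let $P_1,P_2$ be the operators from (a), or those from Theorem 3. First consider the exterior of $\Omega_1$. Take a solution of $P_1u_1=0$ there, with zero initial data and Dirichlet data in $C_c^\infty((0,T)\times\partial\Omega_1)$. Extend it smoothly into $\Omega_1$, keeping it zero near $t=0$.

The source $f=P_1u_1$ is supported over $\overline{\Omega_1}$. The retarded solution of $P_2u_2=f$ therefore equals $u_1$ on $\mathcal O$. So $u_2$ solves the exterior problem for $P_2$ with the same Dirichlet and Neumann data, and the exterior DN maps agree.

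In both cases the propagation speed is at most one; for the metrics this holds because $\varepsilon\psi\ge0$. The boundaries $\partial\Omega_1$ and $\partial\Omega_0$ thus do not communicate in time $T$. The response of each depends only on the coefficients within distance $T/2$ of it.

Choose a cutoff $0\le\chi(x)\le1$ that equals one near $\{\operatorname{dist}(x,\Omega_1)\le T/2\}$ and zero near $\{\operatorname{dist}(x,\partial\Omega_0)\le T/2\}$. Multiply the potentials by $\chi$. In the metric case, replace $\omega_i$ by $1+\chi(\omega_i-1)$. The inner responses are unchanged, and the outer responses are both those of $\Box$. The full DN maps are therefore equal.

(c) Let $(\rho,\theta)$ be polar coordinates on $\mathbb H^n$, let $s$ be the time variable, and put $c=(\cosh s+\cosh\rho)^{-1}$. The map
$$t=1+c\sinh s,\qquad x=c\,(\sinh\rho)\,\theta$$
identifies $\mathbb R\times\mathbb H^n$ with the diamond $\{|t-1|+|x|<1\}$. It pulls $g_0$ back to $c^2(-ds^2+g_{\mathbb H^n})$, and
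$$c^{(n+3)/2}(\Box+q)\,c^{-(n-1)/2}=\partial_s^2-\Delta_{\mathbb H^n}-\tfrac{(n-1)^2}{4}+c^2q.$$
The diamond is causally convex, so retarded solutions correspond. Its part in $z<0$ corresponds to $\mathbb R$ times a hyperbolic half-space. Apply Theorem 2 with $T=2$, $\gamma=0$, $a$ small, and $V$ nonzero at the prescribed point. ∎
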